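\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\cx}{cx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{definition*}{Definition}

\title{The generalized Elliott--Halberstam problem in $\F_q[t]$\\ for large $q$ and applications}
\author{Claude}
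\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\alpha$ and $\beta$ be arbitrary bounded functions on the monic polynomials of degrees $M$ and $N$ over $\F_q$, and put $L=M+N$. We prove that $\alpha*\beta$ is equidistributed in arithmetic progressions on average over all moduli of degree at most $L-2$, with a saving of $q^{-1/4}$, in every characteristic. The residue class may be fixed, or may be any separable algebraic function of the modulus of bounded complexity. In this generality the range is sharp. This establishes the generalized Elliott--Halberstam conjecture for such classes in the large finite field limit, whereas the large sieve stops at degree $L/2$. We give applications to product sets and multiplicative functions. The proof combines a dispersion identity, a family of complete lines at infinity, and a spectral radius estimate for perverse sheaves.
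\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
\subsection{Background and main results}

Fix integers $M,N\ge1$ and put $L=M+N$. For a prime power $q$, let $\M_n$ be the affine space of monic polynomials of degree $n$ in $t$ over $\F_q$, and let $P_n$ be the space of all polynomials of degree at most $n$. Given complex functions $\alpha$ on $\M_M(\F_q)$ and $\beta$ on $\M_N(\F_q)$, their Dirichlet convolution is
\[
 (\alpha*\beta)(f)=\sum_{uv=f}\alpha(u)\beta(v),\qquad f\in\M_L(\F_q).
\]
For a function $h$ on $\M_L(\F_q)$, a modulus $d\in\M_D(\F_q)$, and a residue $a$ coprime to $d$, define the discrepancy
\[
 \Delta(h;d,a)=\sum_{f\equiv a\bmod d}h(f)-\frac1{\varphi(d)}\sum_{(f,d)=1}h(f).
\]
We write $s=L-D$, so that each progression has $q^s$ elements.

Over the integers, Bombieri, Friedlander and Iwaniec \cite[Conjecture~1]{BFI} predicted that a general convolution of length $x$ is equidistributed on average over moduli up to $x^{1-\varepsilon}$, provided neither factor is very short and one satisfies a Siegel--Walfisz condition. This is the generalized Elliott--Halberstam conjecture. It implies that infinitely many prime gaps are at most $6$ \cite{Polymath}. The large sieve proves it up to $x^{1/2-\varepsilon}$ \cite{Motohashi}. The estimates beyond $x^{1/2}$ in \cite{BFI,FR,Zhang} need further hypotheses, such as unbalanced lengths or factorable moduli. They concern either a fixed residue class or the roots of a fixed polynomial.

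In the large finite field limit, the degrees are fixed and $q\to\infty$. For bounded $\alpha$ and $\beta$, the conjecture then predicts that
\begin{equation}\label{eq:GEH}
 \sum_{d\in\M_D(\F_q)}|\Delta(\alpha*\beta;d,a_d)|\lesssim_{L,A}\frac{q^L}{(\log q)^A}
\end{equation}
for reduced classes $a_d$ and for $D$ almost as large as $L$. The trivial bound is $O_L(q^L)$, and the large sieve treats $D<L/2$; see \cite{Hsu,DS}. Much longer ranges are known for functions of the factorization type. This is due to Bank, Bary-Soroker and Rosenzweig \cite{BBR} as $q\to\infty$, and to Sawin \cite{Sawin} for large fixed $q$. Both arguments use the fact that the coefficients come from Galois representations. For arbitrary coefficients, we know of no earlier result in this setting that reaches the level $1-\varepsilon$.

We prove \eqref{eq:GEH}, with a power saving, whenever the residue class depends algebraically on the modulus.

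\begin{definition*}
A \emph{residue family} of degree $D$ and complexity at most $c$ is a locally closed subscheme $B\subseteq\M_D\times P_{D-1}$ with the following properties. It is defined over $\F_q$ by at most $c$ equations and one inequation, all of degree at most $c$. The projection $B\to\M_D$ is \'etale. Finally, $a$ is coprime to $d$ for every $(d,a)\in B$.
\end{definition*}

\begin{theorem}\label{thm:main}
Let $1\le D\le L-2$, and let $B$ be a residue family of degree $D$ and complexity at most $c$. For all functions $\alpha,\beta$ with $|\alpha|,|\beta|\le1$,
\begin{equation}\label{eq:main-square}
 \sum_{(d,a)\in B(\F_q)}|\Delta(\alpha*\beta;d,a)|^2
 \lesssim_{L,c}q^{s-1/2}\|\alpha\|_2^2\|\beta\|_2^2+q^{L+s-1}.
\end{equation}
In particular,
\begin{equation}\label{eq:main}
 \sum_{(d,a)\in B(\F_q)}|\Delta(\alpha*\beta;d,a)|\lesssim_{L,c}q^{L-1/4}.
\end{equation}
\end{theorem}

Here $\|\cdot\|_2$ is the unnormalized $\ell^2$ norm. The constants do not depend on the characteristic. The theorem includes the balanced case $M=N$, and it needs no Siegel--Walfisz hypothesis.

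The range of $D$ cannot be extended. For $D=L-1$, there is a residue family for which the left side of \eqref{eq:main} can have order $q^L$; see Proposition~\ref{prop:sharp}.

The classes that occur in sieve problems are usually roots of a polynomial congruence. The theorem covers all separable congruences.

\begin{corollary}\label{cor:roots}
Let $F\in\F_q[t,x]$ have total degree at most $c$, and suppose that it is separable of positive degree as a polynomial in $x$ over $\F_q(t)$. If $|\alpha|,|\beta|\le1$, then
\[
 \sum_{\substack{d\ \mathrm{monic}\\1\le\deg d\le L-2}}\
 \max_{\substack{(a,d)=1\\F(t,a)\equiv0\bmod d}}|\Delta(\alpha*\beta;d,a)|
 \lesssim_{L,c}q^{L-1/4}.
\]
\end{corollary}

An empty maximum is zero. The choice $F=x-a$ gives a fixed residue class, and $F=\prod_i(x+h_i)$ with distinct $h_i$ gives the analogue of the classes in \cite{Zhang}.

Taking indicator functions as coefficients gives a statement about arbitrary product sets.

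\begin{corollary}\label{cor:products}
Let $1\le D\le L-2$, and let $a\in\F_q[t]$ be nonzero of bounded degree. Suppose that $\mathcal A\subseteq\M_M(\F_q)$ and $\mathcal B\subseteq\M_N(\F_q)$ satisfy $|\mathcal A||\mathcal B|/q^{L-1/2}\to\infty$. Then
\[
 \#\{(u,v)\in\mathcal A\times\mathcal B:uv\equiv a\bmod d\}
 =(1+o(1))\frac{|\mathcal A||\mathcal B|}{q^D}
\]
for all but $o(q^D)$ moduli $d\in\M_D(\F_q)$.
\end{corollary}

A multiplicative function can take arbitrary values on the primes of degree $L$. The next result shows that these values are the only obstruction to its equidistribution. Over the integers, Drappeau, Granville and Shao \cite{DGS} reached the level $3/5$ for multiplicative functions supported on smooth numbers.

\begin{corollary}\label{cor:multiplicative}
Let $B$ be as in Theorem~\ref{thm:main}. Let $h$ be a multiplicative function on monic polynomials with $|h|\le1$, and let $h^\flat$ be its restriction to the reducible polynomials of degree $L$. Then
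\[
 \sum_{(d,a)\in B(\F_q)}|\Delta(h^\flat;d,a)|\lesssim_{L,c}q^{L-1/4}.
\]
\end{corollary}

\subsection{Main ideas}

\paragraph{Dispersion and a crossed matrix.}
The left side of \eqref{eq:main-square} leads to a sum over solutions of $uv\equiv u'v'\equiv a\bmod d$. We group the four coefficients as
\[
 \alpha(u)\overline{\beta(v')}\cdot\overline{\alpha(u')}\beta(v).
\]
The sum becomes the quadratic form of a sparse matrix that joins $(u,v')$ to $(u',v)$ and does not depend on $\alpha$ or $\beta$. Pham and Xue \cite[Lemma~3.1]{PX} use the same regrouping to reduce a convolution estimate on spheres to the norm of a centered matrix. We show that our centered matrix is smaller than its typical row sum by a factor $q^{1/2}$.

\paragraph{Why the residue class does not matter.}
A progression $\{dr+a\}$ is an affine space whose points at infinity are the multiples of $d$. They do not depend on $a$, just as the points at infinity in Dvir's Kakeya argument \cite{Dvir} do not depend on the position of a line. At infinity, our correspondence moves the roots of a polynomial one at a time. Letting one root run over $\PP^1$ gives a complete line. The moving root must collide with the roots of $d$, and the condition $(a,d)=1$ keeps the correspondence smooth at these collisions.

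Every divisor in a product of two projective spaces meets all lines in one of the two rulings. The complete lines therefore exclude every branch divisor, tame or wild. This use of rational curves to control covers follows a familiar pattern; see \cite{Kollar}. Together with a tangent computation on the diagonal, it shows that the only invariant simple perverse sheaf is constant.

\paragraph{From sheaves to arbitrary coefficients.}
Tao's algebraic regularity lemma \cite{Tao} handles arbitrary coefficients in dense definable graphs, but our graph is sparse. We instead give the space of all functions a norm which measures the cost of writing a function as a combination of trace functions. Deligne's theorem and the linear complexity bounds of \cite{QST} show that the centered matrix gains $q^{-1/2}$ in this norm. Hence it gains the same factor in spectral radius. Since the matrix is symmetric, this bounds its $\ell^2$ norm. The passage to a spectral radius is related to the tensor power argument of Sawin and Templier \cite{ST}.

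Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:dispersion} introduces the correspondence, and Section~\ref{sec:geometry} studies its geometry. Section~\ref{sec:matrix} proves the matrix estimate, Theorem~\ref{thm:main}, and its sharpness. The corollaries are deduced in Section~\ref{sec:applications}. Section~\ref{sec:maximum} discusses the maximum over all residue classes.

\subsection*{Scope of the results}

The conjecture in \cite{BFI,Polymath} allows $a_d$ to be an arbitrary function of $d$. We do not prove \eqref{eq:GEH} in that generality; our classes come from residue families of bounded complexity. Our constants also depend on $L$. Thus we make no claim for fixed $q$ and growing degree, or over the integers.

\section{Geometric and arithmetic preliminaries}\label{sec:prelim}

From now on, implied constants depend only on $L$ and $c$, and \emph{bounded} means bounded in terms of these two numbers. Theorem~\ref{thm:main} is trivial for bounded $q$, so we assume that $q$ is large. Geometric statements are made over $k=\overline\F_q$.

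\subsection{Polynomials and varieties of bounded complexity}

Let $\PP_n$ be the projective space of lines in $P_n$. A nonzero $f\in P_n$ determines an effective divisor of degree $n$ on $\PP^1$, in which $\infty$ has multiplicity $n-\deg f$. The points of this divisor are the \emph{roots} of $f$. Thus $\M_n\subset\PP_n$ is the open set where $\infty$ is not a root. We put $P_{-1}=0$ and
\[
 X=\PP_M\times\PP_N.
\]
The multiplication map $X\to\PP_L$ is finite and flat. It is \'etale at $(u,v)$ when $u$ and $v$ have no common root. For $f\in P_L$ and $u\in\PP_n$, we denote by $f|_u$ the image of $f$ in the $n$-dimensional space $P_L/uP_{L-n}$.

If $e$ is monic of degree $j$ and $\rho\in P_{n+1}$ is coprime to $e$, then
\begin{equation}\label{eq:bezout}
 \rho P_{j-1}+eP_n=P_{j+n}.
\end{equation}
Indeed, one first solves the congruence modulo $e$ and then divides by $e$.

A variety, morphism, or constructible set has \emph{bounded complexity} if it is described by boundedly many polynomials of bounded degree in boundedly many variables. This property passes to irreducible components, images, smooth loci, and the locus where the fibres of a morphism are geometrically irreducible. The number of components is also bounded. These facts follow by applying the constructibility theorems of \cite[\S9]{EGA} to a universal family over $\mathbb Z$.

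A dense constructible subset of an affine space, defined over $\F_q$ and of bounded complexity, contains the complement of a hypersurface of bounded degree over $\F_q$. By Lang and Weil \cite{LW}, a variety over $\F_q$ of dimension $n$ and bounded complexity has $O(q^n)$ rational points. It has $q^n+O(q^{n-1/2})$ of them if it is geometrically irreducible.

\subsection{Ramification on a product of projective spaces}

A \emph{horizontal line} in $X$ is a curve $\Lambda\times\{v\}$, where $\Lambda\subseteq\PP_M$ is a line. A \emph{vertical line} is a curve $\{u\}\times\Lambda$, where $\Lambda\subseteq\PP_N$ is a line.

Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\C$. For a lisse $\Ql$-sheaf $\cL$ on a dense open subset of $X$, let $\Sigma(\cL)$ be the complement of the largest open set to which $\cL$ extends as a lisse sheaf.

\begin{lemma}\label{lem:purity}
If $\Sigma(\cL)$ is disjoint from some horizontal line and some vertical line, then $\cL$ is constant. Likewise, let $\widetilde X\to X$ be a finite separable surjection from an irreducible normal variety. If its branch locus is disjoint from a line of each kind, then it has degree one.
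\end{lemma}

\begin{proof}
By purity of the branch locus \cite[Exp.~X, \S3]{SGA1}, the set in question is an effective divisor, possibly zero. Its intersection number with lines of both kinds vanishes, so it has bidegree $(0,0)$ and is empty. Finally, $X$ is simply connected \cite[Exp.~X--XI]{SGA1}.
\end{proof}

\subsection{Perverse sheaves and their complexity}

We use the following results from \cite[4.2.4--4.2.6]{BBD}.

\begin{lemma}\label{lem:BBD}
Let $p$ be a smooth morphism whose fibres are nonempty and geometrically connected of dimension $s$. The functor $p^*[s]$ is exact on perverse sheaves and preserves simple objects. If $\mathcal P$ is perverse on the source, then $\pH^j(Rp_!\mathcal P)=0$ for $j>s$. Moreover, $p^*\,\pH^s(Rp_!\mathcal P)[s]$ is a quotient of $\mathcal P$, up to a Tate twist.
\end{lemma}

We also use the theory of weights \cite{Deligne}, \cite[\S5]{BBD}. The functors $p^*$ and $Rp_!$ preserve complexes of weights at most $0$. If $K$ is such a complex, then every simple constituent of $\pH^j(K)$ is pure of weight at most $j$. A pure perverse sheaf is geometrically semisimple. We write $t_K$ for the Frobenius trace function of $K$.

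Sawin, Forey, Fres\'an and Kowalski attach a complexity $\cx(K)$ to each constructible complex on an embedded quasi-projective variety. It is unchanged by shifts and twists. The properties below are contained in \cite[Theorems~5.17, 6.8, 6.15 and Proposition~6.21]{QST}.

\begin{lemma}\label{lem:QST}
For varieties and morphisms of bounded complexity, the following hold.
\begin{enumerate}
\item The constant sheaf has bounded complexity.
\item $\cx(p^*K)\lesssim\cx(K)$ and $\cx(Rp_!K)\lesssim\cx(K)$.
\item The complexities of the simple constituents of all $\pH^j(K)$, counted with multiplicity, have sum $O(\cx(K))$.
\item Every stalk of $K$, and the compactly supported cohomology of $K$, has total dimension $O(\cx(K))$.
\end{enumerate}
\end{lemma}

It is essential for us that these bounds are linear in $\cx(K)$.

\section{A dispersion identity and the associated correspondence}\label{sec:dispersion}

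A residue family is smooth, so each of its connected components with an $\F_q$-point is geometrically irreducible. There are boundedly many such components, and each is a residue family of bounded complexity. In proving Theorem~\ref{thm:main}, we may therefore assume that $B$ is nonempty and geometrically irreducible. Its image in $\M_D$ is then open and dense. Recall that $D\ge1$ and $s\ge2$.

For $b=(d,a)\in B$ and $\rho\in P_s$, put
\[
 \phi(b,\rho)=d\rho+\rho_sa\in P_L,
\]
where $\rho_s$ is the coefficient of $t^s$ in $\rho$. This is linear and injective in $\rho$, and its coefficient of $t^L$ is $\rho_s$. It defines a morphism $\phi:B\times\PP_s\to\PP_L$. The image of $\{b\}\times\M_s$ is the progression $a\bmod d$. The linear system $\phi(b,P_s)$ contains $d$ and $dt^s+a$, so it has no base point on $\PP^1$.

Define
\[
 Z=(B\times\PP_s)\times_{\PP_L}X,\qquad Y=Z\times_BZ.
\]
A point of $Y$ is a tuple $y=(b;\rho,u,v;\rho',u',v')$ with
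\[
 uv=\phi(b,\rho),\qquad u'v'=\phi(b,\rho')\qquad\text{in }\PP_L.
\]
We use the two crossed projections $p_1,p_2:Y\to X$ given by
\[
 p_1(y)=(u,v'),\qquad p_2(y)=(u',v).
\]
The involution that exchanges the two copies of $Z$ exchanges $p_1$ and $p_2$. For $b=(d,a)\in B(\F_q)$, put
\[
 S_b(\alpha,\beta)=\sum_{uv\equiv a\bmod d}\alpha(u)\beta(v).
\]

\begin{lemma}\label{lem:identity}
Let $g(u,v)=\alpha(u)\overline{\beta(v)}$ for monic $u,v$ of degrees $M,N$, and let $g=0$ on the rest of $X(\F_q)$. Then
\[
 \sum_{b\in B(\F_q)}|S_b(\alpha,\beta)|^2=\sum_{y\in Y(\F_q)}g(p_1(y))\overline{g(p_2(y))}.
\]
\end{lemma}

\begin{proof}
Only points with $u,u'\in\M_M$ and $v,v'\in\M_N$ contribute on the right. They correspond bijectively to pairs of solutions of the same congruence $uv\equiv u'v'\equiv a\bmod d$, with $(d,a)\in B(\F_q)$. The summand is $\alpha(u)\beta(v)\overline{\alpha(u')\beta(v')}$.
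\end{proof}

The next lemma is a monodromy computation of the kind used in \cite{BBR}. We prove it here because we need $s=2$ and characteristic two.

\begin{lemma}\label{lem:irreducible}
Let $b=(d,a)$ be a geometric point of $B$ with $d$ squarefree. Then $dr+a$ is squarefree for general $r\in\M_s$, and the fibre $Z_b$ is irreducible of dimension $s$. Consequently, $Y$ is geometrically irreducible of dimension $L+s$.
\end{lemma}

\begin{proof}
We work over the algebraically closed field $\kappa$ over which $b$ is given. If $\rho_s=0$ and $\rho$ is otherwise general, then $\phi(b,\rho)=d\rho$ has $L$ distinct roots. This is an open condition on $\PP_s$, which proves the first assertion. Let $G\subseteq\mathfrak S_L$ be the Galois group of $dr+a$ over the function field of $\M_s$.

Consider triples $(r,\xi_1,\xi_2)$ in which $\xi_1\ne\xi_2$ are roots of $dr+a$. Since $(a,d)=1$, we have $d(\xi_i)\ne0$, and the conditions on $r$ are $r(\xi_i)=-a(\xi_i)/d(\xi_i)$. They are independent because $s\ge2$. The triples therefore form an affine bundle over an open subset of the plane. Hence $G$ is doubly transitive.

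Let $\delta$ be a root of $d$. Choose $\lambda\in P_s$ whose roots are $\infty$, $\delta$, and $s-2$ general points. Choose also $r\in\M_s$ with $dr+a$ squarefree. The polynomial
\[
 f_\epsilon=d\lambda+\epsilon(dr+a)
\]
has distinct roots over an algebraic closure of $\kappa((\epsilon))$. Its reduction modulo $\epsilon$ has the double root $\delta$ and $L-2$ simple roots on $\PP^1$. The simple roots lift by Hensel's lemma. On the other hand, every $\xi\in\delta+\epsilon\kappa[[\epsilon]]$ satisfies $f_\epsilon(\xi)\equiv\epsilon a(\delta)\not\equiv0\bmod\epsilon^2$. The Galois group of $f_\epsilon$ is thus generated by a transposition. By specialization, $G$ contains a transposition, so $G=\mathfrak S_L$.

The map $Z_b\to\PP_s$ is finite and flat. Its geometric generic fibre is the set of $M$-element sets of roots, on which $G$ acts transitively. Hence $Z_b$ is irreducible. Finally, $Y\to B$ is flat with geometric generic fibre $Z_b\times Z_b$, so $Y$ is irreducible of dimension $D+2s=L+s$.
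\end{proof}

\section{Lines at infinity and invariant sheaves}\label{sec:geometry}

Our explicit computations take place where $\rho_s=0$. Since $B\to\M_D$ is \'etale, a tangent vector to $B$ is given by an arbitrary $\dot d\in P_{D-1}$. The variation of $a$ enters $\phi$ with the factor $\rho_s$. Therefore,
\begin{equation}\label{eq:differential}
 \dot\phi=\dot d\rho+\phi(b,\dot\rho)\qquad\text{when }\rho_s=0,
\end{equation}
where $\dot\rho\in P_s$.

Call $x=(u,v)\in X$ a \emph{standard point} if $uv$ has $L$ distinct roots, one of which is $\infty$, and if every monic polynomial formed from $D$ of the finite roots lies in the image of $B$. That image is open and dense. Thus there are standard points at which $\infty$ is a root of $u$, and others at which it is a root of $v$.

For an open set $U\subseteq X$, let $Y_U$ be the open set of all $y\in Y$ such that $p_1$ and $p_2$ are smooth at $y$ and $p_1(y),p_2(y)\in U$.

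\subsection{The diagonal and invariant subvarieties}

Call $z\in Z$ \emph{regular} if both $Z\to X$ and $Z\to B\times\PP_s$ are \'etale at $z$. In that case $Y$ is smooth at $(z,z)$. The maps $p_1$ and $p_2$ are smooth there as well, since their restrictions to the diagonal are \'etale. If $x$ is the image of $z$ in $X$, we identify $T_zZ$ with $T_xX$ and put
\[
 V_z=\ker(T_zZ\to T_bB)\subseteq T_xX.
\]
Let $X^{\mathrm{sp}}$ be the set of $x\in X$ for which the spaces $V_z$, over all regular $z$ above $x$, span $T_xX$. Spanning is an open condition on the $L$-fold fibre product of the regular locus over $X$, and this product is \'etale over $X$. Hence $X^{\mathrm{sp}}$ is open. It has bounded complexity and is defined over $\F_q$.

\begin{lemma}\label{lem:spanning}
Every standard point lies in $X^{\mathrm{sp}}$.
\end{lemma}

\begin{proof}
Let $x=(u,v)$ be standard, and put $f=uv$, a polynomial of degree $L-1$. Fix a finite root $\xi$ of $f$. Since $s\ge2$, we can write $f=d\rho$ with $d\in\M_D$ so that both $\infty$ and $\xi$ are roots of $\rho\in P_s$. Choose $b\in B$ above $d$, and put $z=(b,\rho,u,v)$.

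By \eqref{eq:bezout}, the variations \eqref{eq:differential} with $\dot\rho\in P_{s-1}$ fill $P_{L-1}$. The variation $\dot\rho=t^s$ gives $dt^s+a$, which has degree $L$. Thus $\phi$ is \'etale at $(b,\rho)$. The map $X\to\PP_L$ is \'etale at $x$, so $z$ is regular.

Identify $T_xX$ with $P_L/\langle f\rangle$. Then $V_z$ is the image of $\phi(b,P_s)$, so it contains $f/(t-\xi)$ and $dt^s+a$. As $\xi$ varies, the polynomials $f/(t-\xi)$ span $P_{L-2}$. Together with $f$ and one polynomial of degree $L$, they span $P_L$.
\end{proof}

\begin{lemma}\label{lem:subvarieties}
Let $U\subseteq X^{\mathrm{sp}}$ be a nonempty open set, and let $W,W'\subseteq U$ be closed. Suppose that $p_1^{-1}(W)$ and $p_2^{-1}(W')$ agree on $Y_U$. Then $W=W'$, and this set is either empty or equal to $U$.
\end{lemma}

\begin{proof}
Every $x\in U$ has a regular point $z$ above it. The point $y=(z,z)$ lies in $Y_U$, and $p_1(y)=p_2(y)=x$. This gives $W=W'$.

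Suppose that $W$ is nonempty. Give it the reduced structure and let $x$ be a smooth point of $W$. Let $z$ be any regular point above $x$, and put $y=(z,z)$. Since $p_1$ and $p_2$ are smooth at $y$, the two inverse images of $W$ are reduced near $y$. They therefore have the same tangent space at $y$.

The space $T_yY$ consists of the pairs $(\zeta,\zeta')\in(T_xX)^2$ with $\zeta-\zeta'\in V_z$. Write tangent vectors to $X$ in components along $\PP_M$ and $\PP_N$. For $(\theta_1,\theta_2)\in V_z$, take $\zeta=(\theta_1,0)$ and $\zeta'=(0,-\theta_2)$. Then
\[
 dp_2(\zeta,\zeta')=0,\qquad dp_1(\zeta,\zeta')=(\theta_1,-\theta_2).
\]
It follows that $(\theta_1,-\theta_2)\in T_xW$. These vectors span $T_xX$ as $z$ varies, because $x\in X^{\mathrm{sp}}$. Hence $\dim W=L$ and $W=U$.
\end{proof}

\subsection{Complete lines}

\begin{proposition}\label{prop:lines}
There is a morphism $\gamma:\PP^1\to Y$ such that $p_1$ is smooth at every point of its image, $p_1\circ\gamma$ is an isomorphism onto a vertical line, and $p_2\circ\gamma$ is constant with value in $X^{\mathrm{sp}}$. The same holds with a horizontal line.
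\end{proposition}

\begin{proof}
Choose a standard point $(u,v)$ at which $\infty$ is a root of $u$. Since $2\le s\le L$, we can write $s=s_1+s_2$ with $1\le s_1\le M$ and $1\le s_2\le N$. Factor
\[
 u=d_1\lambda,\qquad v=v_0w_0,\qquad v_0=d_2\mu.
\]
Here $\lambda\in P_{s_1}$ has the root $\infty$. The polynomials $d_1,d_2,\mu,w_0$ are monic of degrees $M-s_1$, $N-s_2$, $s_2-1$, and $1$. Choose $b\in B$ above $d=d_1d_2$. For $w\in\PP_1$, define $\gamma(w)\in Y$ by
\[
 \rho=\lambda\mu w_0,\qquad \rho'=\lambda\mu w,\qquad u'=u,\qquad v'=v_0w.
\]
Both $\rho_s$ and $\rho'_s$ vanish, so $\phi(b,\rho)=uv$ and $\phi(b,\rho')=u'v'$. We have $p_2(\gamma(w))=(u,v)$, which lies in $X^{\mathrm{sp}}$ by Lemma~\ref{lem:spanning}. Also $p_1(\gamma(w))=(u,v_0w)$ parametrizes a vertical line.

It remains to prove smoothness. Since $v$ and $u'$ are determined by division, $Y$ is the subscheme of $B\times\PP_s\times\PP_s\times X$ defined by the $L$ equations
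\[
 \phi(b,\rho)|_u=0,\qquad\phi(b,\rho')|_{v'}=0,
\]
and $p_1$ is the projection to $X$. By the Jacobian criterion and \eqref{eq:differential}, it suffices to show that
\begin{equation}\label{eq:jacobian}
 (\dot d,\dot\rho,\dot\rho')\longmapsto
 \Bigl(\bigl(\dot d\rho+\phi(b,\dot\rho)\bigr)\big|_u,\
       \bigl(\dot d\rho'+\phi(b,\dot\rho')\bigr)\big|_{v'}\Bigr)
\end{equation}
is surjective for every $w$. The first component is surjective, since $\dot d\rho+\phi(b,\dot\rho)$ fills $P_L$ as in Lemma~\ref{lem:spanning}.

Now take $\dot\rho=0$ and $\dot d=d_1e$, with $e\in P_{N-s_2-1}$. Then $\dot d\rho=u\cdot e\mu w_0$, so the first component vanishes. Take $\dot\rho'=wh$ with $h\in P_{s-2}$. The second component is the restriction to $v'$ of
\[
 d_1w\,(e\lambda\mu+d_2h).
\]
The polynomials $\lambda\mu$ and $d_2$ are coprime. By \eqref{eq:bezout}, the last factor ranges over $P_{N+s_1-2}\supseteq P_{N-2}$. The polynomial $v_0$ is monic of degree $N-1$ and is coprime to $d_1$. We therefore obtain all of
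\[
 wP_{L-1}/v'P_M\cong k[t]/(v_0).
\]
This is the hyperplane in $P_L/v'P_M$ of elements vanishing at the root of $w$. The linear system $\phi(b,P_s)$ has no base point, so some $\dot\rho'$, with $\dot d=0$ and $\dot\rho=0$, gives an element outside this hyperplane. Hence \eqref{eq:jacobian} is surjective.

For the horizontal line, interchange the two factors of $X$ and, at the same time, the two copies of $Z$.
\end{proof}

\subsection{Irreducibility of the fibres}

Let $Y_1\subseteq Y$ be the smooth locus of $p_1$. It is a nonempty smooth irreducible variety.

\begin{proposition}\label{prop:fibres}
The generic fibre of $p_1:Y_1\to X$ is geometrically irreducible.
\end{proposition}

\begin{proof}
Let $E$ be the algebraic closure of $k(X)$ in $k(Y_1)$. It is a finite separable extension of $k(X)$. Let $\nu:\widetilde X\to X$ be the normalization of $X$ in $E$, and put $n=\deg\nu$. We must show that $n=1$.

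Since $Y_1$ is normal, $p_1$ factors through $\widetilde X$. Every point of $Y_1$ lies on an \'etale local section of $p_1$, so its image lies on an \'etale local section of $\nu$. The variety $\widetilde X$ is normal, and hence such a section is a local isomorphism. Thus $Y_1$ maps into the locus $\widetilde X^{\mathrm{et}}$ where $\nu$ is \'etale. By Proposition~\ref{prop:lines}, some vertical line lifts to $\widetilde X^{\mathrm{et}}$.

Let $\mathcal H$ be the variety of parametrized vertical lines $\PP^1\to X$. Evaluation at $0$ makes it a fibre bundle over $X$ with irreducible fibres. So $\mathcal H\times_X\widetilde X$ is irreducible and finite over $\mathcal H$. Let $\widetilde{\mathcal H}$ be the scheme of lifts of these lines to $\widetilde X^{\mathrm{et}}$. It is nonempty. It is \'etale over $\mathcal H$, because lifts through an \'etale map extend uniquely over nilpotent thickenings. The evaluation map
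\[
 \widetilde{\mathcal H}\longrightarrow\mathcal H\times_X\widetilde X^{\mathrm{et}}
\]
is therefore \'etale, and its image is a dense open subset of $\mathcal H\times_X\widetilde X$.

It follows that a general vertical line has $n$ distinct lifts to $\widetilde X^{\mathrm{et}}$, one through each point above its value at $0$. Distinct lifts through an \'etale map differ at every point. A point of the normal variety $X$ has at most $n$ preimages, so these lifts account for the whole inverse image of the line. The line is thus disjoint from the branch locus of $\nu$. The same argument applies to horizontal lines, and Lemma~\ref{lem:purity} gives $n=1$.
\end{proof}

The set of $x\in X^{\mathrm{sp}}$ whose fibre in $Y_1$ is geometrically irreducible is therefore dense. It is constructible of bounded complexity over $\F_q$. Choose an open set
\[
 X^\circ\subseteq\M_M\times\M_N
\]
contained in it, whose complement is a hypersurface of bounded degree over $\F_q$. Put $Y^\circ=Y_{X^\circ}$.

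Each fibre of $p_1:Y^\circ\to X^\circ$ is open in the corresponding fibre of $Y_1$, and it contains a diagonal point. By symmetry, both maps $p_1,p_2:Y^\circ\to X^\circ$ are smooth, with nonempty geometrically irreducible fibres of dimension $s$. From now on, pullbacks and pushforwards of perverse sheaves refer to these two maps.

\subsection{Invariant perverse sheaves}

\begin{proposition}\label{prop:sheaves}
Let $\G$ and $\G'$ be simple perverse sheaves on $X^\circ$ over $k$. If $p_1^*\G\cong p_2^*\G'$ on $Y^\circ$, then both are isomorphic to $\Ql[L]$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:subvarieties} to the supports of $\G$ and $\G'$, with $U=X^\circ$. Both sheaves have full support. They are therefore the intermediate extensions of $\cL[L]$ and $\cL'[L]$, for irreducible lisse sheaves $\cL,\cL'$ on a dense open set. The sheaves $p_1^*\cL$ and $p_2^*\cL'$ are isomorphic at the generic point of $Y$. Put $\Sigma=\Sigma(\cL)$ and $\Sigma'=\Sigma(\cL')$.

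We claim that, for every $y\in Y$ at which $p_1$ is smooth,
\begin{equation}\label{eq:transfer}
 p_2(y)\notin\Sigma'\quad\Longrightarrow\quad p_1(y)\notin\Sigma.
\end{equation}
Indeed, $Y$ is smooth near $y$, and the hypothesis implies that $p_1^*\cL$ extends to a lisse sheaf there. Let $j$ be the inclusion in $X$ of the open set carrying $\cL$. By smooth base change, $p_1^*j_*\cL$ is this lisse extension near $y$. Restricting to an \'etale local section of $p_1$ shows that $j_*\cL$ is lisse near $p_1(y)$. This proves \eqref{eq:transfer}. The implication with the two sides interchanged holds by symmetry.

Lemma~\ref{lem:subvarieties}, with $U=X^{\mathrm{sp}}$, now shows that $\Sigma$ and $\Sigma'$ are disjoint from $X^{\mathrm{sp}}$. Let $\gamma$ be either curve from Proposition~\ref{prop:lines}. The value of $p_2\circ\gamma$ lies outside $\Sigma'$, so \eqref{eq:transfer} shows that the line $p_1(\gamma(\PP^1))$ misses $\Sigma$. By Lemma~\ref{lem:purity}, $\cL$ is constant. The same holds for $\cL'$. Both have rank one, since they are irreducible.
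\end{proof}

\section{The matrix estimate and the sharp range of moduli}\label{sec:matrix}

\subsection{A square-root saving for the centered matrix}

Let $\mathcal E$ be the space of complex functions on $X^\circ(\F_q)$, with the counting inner product. Define
\[
 Tg(x)=q^{-s}\sum_{\substack{y\in Y^\circ(\F_q)\\p_2(y)=x}}g(p_1(y)).
\]
The matrix of $T$ is real and symmetric. Let $\Pi$ be the orthogonal projection onto the functions of mean zero.

\begin{proposition}\label{prop:matrix}
One has $\|\Pi T\Pi\|_{2\to2}\lesssim q^{-1/2}$.
\end{proposition}

\begin{proof}
For $g\in\mathcal E$, put
\[
 \|g\|_*=\inf\Bigl\{\sum_i|c_i|\cx(\G_i):g=\sum_ic_it_{\G_i}\Bigr\}.
\]
The sums are finite, and the $\G_i$ range over simple perverse sheaves on $X^\circ$ over $\F_q$ that are pure of weight $0$. The infimum is finite, since skyscraper sheaves are allowed. The stalks of each $\G_i$ lie in degrees at most $0$, so their Frobenius eigenvalues have modulus at most one. Lemma~\ref{lem:QST} then gives $\|g\|_\infty\lesssim\|g\|_*$. Thus $\|\cdot\|_*$ is a norm.

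We first bound $\Pi$ in this norm. Let $\G$ be one of the allowed sheaves. Its compactly supported cohomology lies in degrees at most $L$ and has weights at most $L$. Since $|X^\circ(\F_q)|\ge q^L/2$, the trace formula shows that the mean of $t_\G$ is $O(q^{-L/2}\cx(\G))$. The sheaf $\Ql[L](L/2)$ has constant trace function $(-1)^Lq^{-L/2}$, so $\|1\|_*\lesssim q^{L/2}$. Consequently,
\begin{equation}\label{eq:Pi}
 \|\Pi g\|_*\lesssim\|g\|_*\qquad(g\in\mathcal E).
\end{equation}

Next put $K=Rp_{2!}\,p_1^*\G$. It has weights at most $0$, and
\[
 q^s\,Tt_\G=t_K=\sum_j(-1)^jt_{\pH^j(K)}.
\]
Since $p_1^*\G[s]$ is perverse, Lemma~\ref{lem:BBD} gives $\pH^j(K)=0$ for $j>2s$.

Let $\G'$ be a geometric simple constituent of $\pH^{2s}(K)$. By Lemma~\ref{lem:BBD}, $p_2^*\G'[s]$ is a geometric simple constituent of $p_1^*\G[s]$. By the same lemma, it has the form $p_1^*\G''[s]$ for a geometric simple constituent $\G''$ of $\G$. Proposition~\ref{prop:sheaves} shows that $\G'$ is constant. Every simple constituent of $\pH^{2s}(K)$ over $\F_q$ is pure, hence geometrically semisimple, and hence geometrically constant. The trace function of $\pH^{2s}(K)$ is therefore constant, and $\Pi$ annihilates it.

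The simple constituents of the remaining $\pH^j(K)$ are pure of weights $w\le2s-1$. The trace function of each is $q^{w/2}$ times that of an allowed sheaf of the same complexity. By Lemma~\ref{lem:QST}, these complexities have sum $O(\cx(\G))$. Together with \eqref{eq:Pi}, this gives
\[
 \|\Pi Tt_\G\|_*\lesssim q^{-s}q^{(2s-1)/2}\cx(\G)=q^{-1/2}\cx(\G).
\]
The implied constant does not depend on $\G$. By the definition of the norm,
\[
 \|\Pi Tg\|_*\lesssim q^{-1/2}\|g\|_*\qquad(g\in\mathcal E).
\]

If $g$ is an eigenvector of $\Pi T\Pi$ with eigenvalue $\tau\ne0$, then $\Pi g=g$ and $\Pi Tg=\tau g$. Hence $|\tau|\lesssim q^{-1/2}$. The operator $\Pi T\Pi$ is self-adjoint, so the proposition follows.
\end{proof}

\subsection{The mean square of the discrepancy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\mathbb E\alpha$ and $\mathbb E\beta$ for the means of $\alpha$ and $\beta$. Suppose first that one of them is zero, and allow $|\alpha|,|\beta|\le2$. Let $g$ be as in Lemma~\ref{lem:identity}. Then $g$ is bounded and has sum zero. The set $X^\circ$ omits $O(q^{L-1})$ monic pairs, so on $X^\circ(\F_q)$ we have $g=\Pi g+O(q^{-1})$.

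By Lemma~\ref{lem:irreducible}, $Y$ has $O(q^{L+s})$ rational points, and $O(q^{L+s-1})$ of them lie outside $Y^\circ$. Lemma~\ref{lem:identity} and Proposition~\ref{prop:matrix} now give
\begin{equation}\label{eq:mean-zero}
 \sum_{b\in B(\F_q)}|S_b(\alpha,\beta)|^2
 =q^s\langle T\Pi g,\Pi g\rangle+O(q^{L+s-1})
 \lesssim q^{s-1/2}\|\alpha\|_2^2\|\beta\|_2^2+q^{L+s-1}.
\end{equation}

For general $\alpha$ and $\beta$, write
\[
 S_b(\alpha,\beta)=S_b(\alpha-\mathbb E\alpha,\beta)+S_b(\mathbb E\alpha,\beta-\mathbb E\beta)
                  +\mathbb E\alpha\,\mathbb E\beta\,S_b(1,1).
\]
The first two terms are covered by \eqref{eq:mean-zero}, because taking or subtracting the mean does not increase the $\ell^2$ norm. If $d$ is squarefree, then Lemma~\ref{lem:irreducible} and the Lang--Weil estimate give $S_b(1,1)=q^s+O(q^{s-1/2})$. There are $O(q^{D-1})$ other points $b$, and for them $S_b(1,1)\le2^Lq^s$. Since $D+2s=L+s$, we obtain
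\begin{equation}\label{eq:variance}
 \sum_{b\in B(\F_q)}\bigl|S_b(\alpha,\beta)-q^s\,\mathbb E\alpha\,\mathbb E\beta\bigr|^2
 \lesssim q^{s-1/2}\|\alpha\|_2^2\|\beta\|_2^2+q^{L+s-1}.
\end{equation}

Only $O(q^{L-1})$ pairs $(u,v)$ have $(uv,d)\ne1$, and $\varphi(d)=q^D(1+O(q^{-1}))$. Hence
\begin{equation}\label{eq:main-term}
 \Delta(\alpha*\beta;d,a)=S_b(\alpha,\beta)-q^s\,\mathbb E\alpha\,\mathbb E\beta+O(q^{s-1}).
\end{equation}
Since $|B(\F_q)|\lesssim q^D$, this proves \eqref{eq:main-square}. The right side of \eqref{eq:main-square} is $O(q^{L+s-1/2})$, and Cauchy--Schwarz gives \eqref{eq:main}.
\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
Let $D=L-1$ and let $q$ be large. There are a residue family $B$ of degree $D$ and complexity $O_L(1)$, and functions $|\alpha|,|\beta|\le1$, such that
\[
 \sum_{(d,a)\in B(\F_q)}|\Delta(\alpha*\beta;d,a)|\gtrsim_Lq^L.
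\]
\end{proposition}

\begin{proof}
Let $B$ consist of the pairs $(d,a)$ in which $d(0)$ and $d(1)$ are distinct and nonzero, and $a$ is the constant $d(0)d(1)/(d(1)-d(0))$. Then $a/d(0)=1+a/d(1)$. Let $\psi$ be a nontrivial multiplicative character of $\F_q$, with $\psi(0)=0$, and put
\[
 \omega(f)=\psi(f(0))\overline{\psi(f(1))}.
\]
Take $\alpha$ and $\beta$ to be the restrictions of $\omega$. Their means are $O(q^{-1})$.

For $f=d\cdot(t+\eta)+a$, we have $f(0)/d(0)=f(1)/d(1)=\eta+a/d(0)$. Thus $\omega(f)=\omega(d)$ for all but one $\eta\in\F_q$. Formula \eqref{eq:main-term} remains valid for $s=1$, so
\[
 |\Delta(\alpha*\beta;d,a)|=S_b(1,1)+O(1).
\]
The sum of this expression over $b$ is $|Z(\F_q)|+O(q^{L-1})$, where $Z$ is defined as in Section~\ref{sec:dispersion}.

Choose $b\in B(\F_q)$ such that $d$ splits into distinct linear factors over $\F_q$, and take $\rho=1\in P_1$. Dividing the $L$ roots of $d\rho$ into sets of sizes $M$ and $N$ gives a rational point of $Z$ at which $Z\to B\times\PP_1$ is \'etale. The component through this smooth point is geometrically irreducible of dimension $L$. Hence $|Z(\F_q)|\gtrsim q^L$.
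\end{proof}

\section{Congruences, product sets, and multiplicative functions}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:roots}]
Fix $1\le D\le L-2$. Since $F$ is separable, the ideal $(F,\partial_xF)$ contains a nonzero polynomial $R\in\F_q[t]$ of bounded degree. Let $B_F$ be the subscheme of $\M_D\times P_{D-1}$ defined by
\[
 F(t,a)\equiv0\bmod d,\qquad\operatorname{Res}(d,aR)\ne0.
\]
The derivative of the $D$ equations with respect to $a$ is multiplication by $\partial_xF(t,a)$ on $k[t]/(d)$. It is invertible because $R$ is a unit modulo $d$. Thus $B_F$ is a residue family of bounded complexity.

Theorem~\ref{thm:main} bounds the contribution of the moduli coprime to $R$. There are $O(q^{D-1})$ other moduli, and each contributes $O(q^s)$. Summing over $D$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:products}]
Put $\sigma=|\mathcal A||\mathcal B|/q^L$, so that $\sigma q^{1/2}\to\infty$. Apply \eqref{eq:variance} to $\alpha=\1_{\mathcal A}$, $\beta=\1_{\mathcal B}$, and the family $B_F$ with $F=x-a$ and $R=1$. This gives
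\[
 \sum_{b\in B_F(\F_q)}|S_b(\1_{\mathcal A},\1_{\mathcal B})-\sigma q^s|^2
 \lesssim(\sigma q^{-1/2}+q^{-1})q^{D+2s}=o\bigl(q^D(\sigma q^s)^2\bigr).
\]
All but $O(q^{D-1})$ moduli occur in $B_F$. Chebyshev's inequality gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multiplicative}]
Let $\lambda$ be a partition of $L$ with at least two parts. Let $M$ be its largest part, and let $e_\lambda$ be the multiplicity of $M$. Let $\alpha_\lambda$ be the restriction of $h$ to the irreducible polynomials of degree $M$. Let $\beta_\lambda$ be its restriction to the polynomials whose factorization type is $\lambda$ with one part $M$ removed. On squarefree polynomials,
\[
 h^\flat=\sum_\lambda e_\lambda^{-1}\,\alpha_\lambda*\beta_\lambda.
\]
Theorem~\ref{thm:main} applies to each term.

The difference of the two sides is bounded and is supported on the $q^{L-1}$ polynomials that are not squarefree. If $d$ is squarefree, then Lemma~\ref{lem:irreducible} shows that the progression contains $O(q^{s-1})$ of them. The other moduli account for $O(q^{D-1})$ points of $B$. The difference therefore contributes $O(q^{L-1})$ in total.
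\end{proof}

\section{The maximum over all residue classes}\label{sec:maximum}

The mean square estimate allows the class to be chosen freely, for each modulus, from a growing number of families.

\begin{proposition}
Let $1\le D\le L-2$, and let $B_1,\ldots,B_J$ be residue families of degree $D$ and complexity at most $c$. If $|\alpha|,|\beta|\le1$, then
\[
 \sum_{d\in\M_D(\F_q)}\ \max_{a:\,(d,a)\in\bigcup_iB_i(\F_q)}|\Delta(\alpha*\beta;d,a)|
 \lesssim J^{1/2}q^{L-1/4}.
\]
\end{proposition}

\begin{proof}
Bound the square of each maximum by the sum of the squares, and apply \eqref{eq:main-square} to each $B_i$. Then use Cauchy--Schwarz in $d$.
\end{proof}

This is nontrivial for $J=o(q^{1/2})$. An arbitrary map $d\mapsto a_d$ has complexity growing with $q$, and our argument does not control it. In view of Theorem~\ref{thm:main} and Proposition~\ref{prop:sharp}, we expect the following statement, which remains open.

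\begin{conjecture}
For $1\le D\le L-2$, there is $\delta=\delta(L)>0$ such that
\[
 \sum_{d\in\M_D(\F_q)}\max_{(a,d)=1}|\Delta(\alpha*\beta;d,a)|\lesssim_Lq^{L-\delta}
\]
for all functions $\alpha,\beta$ with $|\alpha|,|\beta|\le1$.
\end{conjecture}

\end{document}
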